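\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Weak-strong uniqueness Vlasov--Maxwell]{Weak-strong uniqueness for
Vlasov--Maxwell systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Finite-energy weak solutions to the three-dimensional Vlasov--Maxwell system,
relativistic or not, are shown to coincide with a strong solution that has the same
data. No bound beyond those of the DiPerna--Lions theory is imposed on the weak
solution. The proof rests on a relative entropy that is quadratic near the strong
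solution and equals the kinetic energy far from it. This choice cancels the work of
the electric field on the current of the weak solution, which is not known to be
integrable. A second relative entropy covers renormalized solutions and algebraic
momentum tails. As applications, the Newtonian limit of weak solutions is obtained
with a rate and, by means of a recent global regularity theorem, the relativistic
system is shown to be globally well posed for generic data in the energy space.
\end{abstract}

\keywords{Vlasov--Maxwell system, weak-strong uniqueness, relative entropy,
renormalized solutions, generic well-posedness, Newtonian limit.}

\subjclass[2020]{35A02, 35Q83, 35Q61, 82D10.}

\maketitle

\section{Introduction}

The Vlasov--Maxwell system is the basic kinetic model for a collisionless plasma.
Global weak solutions with finite energy were constructed in 1989 by DiPerna and
Lions \cite{DiLi89}; the relativistic case is worked out by Rein \cite{Rei04}.
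Classical solutions exist locally in time \cite{GlSt86,Wol84}, and their global
existence for the relativistic one-species system is the subject of the recent
preprint \cite{OAI26}. The relation between the two theories has remained open.
Classical solutions are unique among classical solutions, but to our knowledge it has
not been excluded that a different DiPerna--Lions solution starts from the same
smooth, compactly supported datum. In this paper, we exclude it.

\subsection{Setting}

The density $f(t,x,p)\ge0$ of particles with position $x\in\R^3$ and momentum
$p\in\R^3$ and the electromagnetic field $U=(E,B)(t,x)$ satisfy
\begin{align}
  &\pa_t f+v\cdot\na_x f+F\cdot\na_p f=0,\qquad F=E+\frac{v}{c}\times B,
  \label{1.vl}\\
  &\pa_t U=c\M U-(j,0),\qquad \M U=(\curl B,-\curl E),\qquad j=\int_{\R^3}vf\,dp,
  \label{1.max}
\end{align}
with initial data $(f^0,U^0)$. Here, $c\ge1$ is the speed of light and
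$v=\na\omega(p)$ is the velocity associated with the particle energy $\omega$.
The total energy is
$$
  \E(f,U)=\iint\omega f\,dxdp+\frac12\int|U|^2dx .
$$

The difficulty in comparing two solutions $(f,U)$ and $(\bar f,\bar U)$ appears in
the formal identity
\begin{equation}\label{1.formal}
  \frac12\frac{d}{dt}\int|U-\bar U|^2dx=-\int(E-\bar E)\cdot(j-\bar j)dx .
\end{equation}
The field of a weak solution lies in $L^2$. Its current is only known to lie in
$L^1\cap L^{4/3}$ in the relativistic case and in $L^1\cap L^{5/4}$ in the
nonrelativistic case, even if $f$ is bounded. Thus, the right-hand side of
\eqref{1.formal} need not be defined, however smooth $(\bar f,\bar U)$ is. For the
Vlasov--Poisson system, the field gains one derivative over the charge density, and
this gain is used in uniqueness results such as \cite{Loe06}. The energy estimate
for \eqref{1.max} has no such gain.

Earlier results avoid the difficulty by additional hypotheses or by a special choice
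of the reference solution. Brigouleix and Han-Kwan \cite{BrHa22} compare weak
solutions with a Vlasov--Poisson solution under uniform macroscopic bounds, which the
DiPerna--Lions theory does not provide. Conservation of energy and of Casimir
functionals is proved in \cite{BBN20,Sos10} under extra regularity. Energy--Casimir
functionals give the stability of certain steady states \cite{KrRe92}, and modulated
energies apply to monokinetic limits \cite{PuSR04}. The relative entropy method for
weak-strong uniqueness goes back to Dafermos \cite{Daf79}. It has been carried out
for renormalized solutions to reaction-diffusion systems \cite{Fis17} and for
cross-diffusion systems \cite{GHJ26,HJT22}. For collisional kinetic equations
without fields, weak-strong results by other methods are given in \cite{Lio94,Wan26}.

\subsection{Definitions and assumptions}

We work under the following hypotheses.
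\begin{enumerate}
\item[(A1)] Particle energy: Either $\omega=1+c^2(\sqrt{1+|p|^2/c^2}-1)$
(relativistic case, $\sigma:=1$) or $\omega=1+|p|^2/2$ (nonrelativistic case,
$\sigma:=2$).
\item[(A2)] Initial data: $(f^0,U^0)$ belongs to the set $X$ of all pairs $(f,U)$
such that $f\ge0$, $\diver E=\int f\,dp$, $\diver B=0$, and
$$
  \|(f,U)\|_X:=\|f\|_2+\|\omega f\|_1+\|U\|_2<\infty .
$$
\end{enumerate}
The set $X$ is a complete metric space. The two divergence constraints play no role
in the stability estimates. We set $w(p)=\la p\ra^{\sigma-1}$, where
$\la p\ra=(1+|p|^2)^{1/2}$. Then
\begin{equation}\label{1.elem}
  |v|\le|p|,\qquad |v|^2\le2\omega,\qquad |v|\le\omega\le1+|p|^2/2,\qquad
  |F|\le2w|U| .
\end{equation}
With constants that depend on $c$, we also have $|v|\le Cw$ and
$\omega\le C\la p\ra w$, as well as $w\le C|v|$ for $|p|\ge1$. Moreover,
\begin{equation}\label{1.rad}
  \diver_pF=0,\qquad F\cdot\na_p\phi=E\cdot\na_p\phi
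  \quad\mbox{if $\phi$ is radial in $p$}.
\end{equation}

A {\em weak solution} on $[0,T]$ is a pair $f\in C_w([0,T];L^2(\R^6))$, $f\ge0$,
and $U\in C_w([0,T];L^2(\R^3))$ that attains the initial data, solves
\eqref{1.vl}--\eqref{1.max} in the sense of distributions, and satisfies
\begin{equation}\label{1.ineq}
  \E(f(t),U(t))\le\E(f^0,U^0),\qquad\|f(t)\|_2\le\|f^0\|_2\qquad\mbox{for }0\le t\le T.
\end{equation}
Both inequalities are part of the existence theory; see Section \ref{sec.ex}.
A {\em strong solution} is a weak solution $(\bar f,\bar U)$ for which
\begin{equation}\label{1.strong}
  a(t):=\|\bar E(t)\|_\infty\quad\mbox{and}\quad
  b(t):=\|w\na_p\bar f(t)\|_{L^\infty_xL^2_p}\quad\mbox{belong to }L^1(0,T).
\end{equation}
This condition involves no derivative in $x$ and no bound for $\bar B$ other than
the energy.

Our second notion of solution needs only $f^0\ge0$ and $\E(f^0,U^0)<\infty$. We call
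$(f,U)$ a {\em renormalized solution} if $U\in C_w([0,T];L^2(\R^3))$ solves
\eqref{1.max} with datum $U^0$, the first inequality in \eqref{1.ineq} holds for
a.e.\ $t$, and there is a measurable family $\nu=\nu_{t,x,p}$ of probability measures
on $[0,\infty)$ with barycenter $f$ such that
\begin{equation}\label{1.ren}
  \int_0^T\iint\la\nu,\beta\ra(\pa_t\varphi+v\cdot\na_x\varphi+F\cdot\na_p\varphi)
  \,dxdpdt+\iint\beta(f^0)\varphi(0)\,dxdp=0
\end{equation}
for all $\beta\in C_b^1([0,\infty))$ and $\varphi\in C_c^1([0,T)\times\R^6)$.
The choice $\nu=\delta_f$ gives the usual notion. We allow general $\nu$, following
the idea of \cite{ArSR13}, because the limits of the standard approximation then
belong to the class (Lemma \ref{lem.ren}).

\subsection{Main results and key ideas of the proofs}

We set $\kappa_0=(2\sigma+1)/4$. Thus, $\kappa_0=3/4$ in the relativistic case and
$\kappa_0=5/4$ in the nonrelativistic case.

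\begin{theorem}[Weak-strong uniqueness]\label{thm.ws}
Let (A1) hold. Let $(f,U)$ be a weak and $(\bar f,\bar U)$ be a strong solution to
\eqref{1.vl}--\eqref{1.max} on $[0,T]$, both with data in $X$, and suppose that
\begin{equation}\label{1.tail}
  \iint\bar f^0\exp(|p|^\kappa)\,dxdp<\infty\quad\mbox{for some }\kappa>\kappa_0 .
\end{equation}
Set
$$
  \delta=\|f^0-\bar f^0\|_2^2+\|U^0-\bar U^0\|_2^2+\|\omega(f^0-\bar f^0)_+\|_1 .
$$
Then, for every $\alpha\in(0,1)$, there is a constant $C>0$, independent of $(f,U)$,
such that
\begin{equation}\label{1.stab}
  \sup_{0\le t\le T}\big(\|f(t)-\bar f(t)\|_2^2+\|U(t)-\bar U(t)\|_2^2\big)
  \le C\delta^\alpha\quad\mbox{if }\delta\le1 .
\end{equation}
In particular, equal initial data imply $(f,U)=(\bar f,\bar U)$ on $[0,T]$.
\end{theorem}

Condition \eqref{1.tail} concerns the initial datum only. It admits compact momentum
support, Maxwellian tails, and, in the relativistic case, J\"uttner tails.

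The proof uses a relative entropy, as in the work of Huo, J\"ungel, and Tzavaras on
Maxwell--Stefan diffusion \cite{HJT22}, and our cutoff resembles theirs. In their generalized system, the quadratic
form in the relative entropy inequality is uniformly coercive only where the weak
solution stays near the range of the strong one. They isolate this region by a cutoff
function. On the complement, they stop taking differences and return to the entropy
inequality of the weak solution, and the errors made there are bounded by the
relative entropy itself \cite[Section 4.4]{HJT22}. Cutoffs inside a relative entropy
were used earlier by Fischer \cite{Fis17}.

In our problem, the bad region consists of the large momenta, and the inequality to
return to is the one for the energy. We split $\omega=\phi+\psi$, where $\phi$
vanishes for $|p|\ge3R$ and $\psi\ge0$ vanishes for $|p|\le R$, and define
\begin{equation}\label{1.H}
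  H_R=\frac{\mu}{2}\|f-\bar f\|_2^2+\frac12\|U-\bar U\|_2^2+\iint\psi f\,dxdp,
  \qquad\mu=R^{2\kappa_0}.
\end{equation}
The last term gains exactly the energy that the field passes to the fast particles.
Their contribution to \eqref{1.formal} therefore cancels, and the remaining current
$\int(f-\bar f)\na_p\phi\,dp$ is bounded in $L^2$ by the first term. Two further
choices close the estimate. First, the cutoff moves outward with speed
$\|\bar E\|_\infty$, so that the flux through it has a sign. Second, the weight $\mu$
lowers the growth rate of $H_R$ from $R^{2\kappa_0}$ to $R^{\kappa_0}$, which is slow
enough for thermal tails. Gronwall's lemma is applied for fixed $R$, and then
$R\to\infty$.

For renormalized solutions, we can cut off in the ratio $f/\bar f$ instead of the
momentum. This removes condition \eqref{1.tail} and the $L^2$ bound for $f$, and it
gives a Lipschitz estimate. Let
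$$
  D(t)=\iint\omega\big(\sqrt f-\sqrt{\bar f}\big)^2dxdp+\frac12\|U-\bar U\|_2^2 .
$$

\begin{theorem}[Weak-strong uniqueness for renormalized solutions]\label{thm.ren}
Let (A1) hold and let $(f,U)$ be a renormalized solution on $[0,T]$. Let
$0\le\bar f\in C^1([0,T]\times\R^6)$ and a continuous field
$\bar U\in C_w([0,T];L^2(\R^3))$ solve \eqref{1.vl}--\eqref{1.max}, have finite
initial energy, and satisfy the energy inequality. Suppose that
\begin{equation}\label{1.Lambda}
  \Lambda(t):=\|\bar E(t)\|_\infty+\sup_{x\in\R^3}\bigg(\int\big(\bar f
  +w^2\omega|\na_p\sqrt{\bar f}|^2\big)dp\bigg)^{1/2}\in L^1(0,T).
\end{equation}
Then, with an absolute constant $C>0$,
$$
  D(t)\le2D(0)\exp\bigg(C\int_0^t\Lambda\,ds\bigg)\quad\mbox{for a.e. }t\in(0,T).
$$
Equal initial data imply $U=\bar U$, $f=\bar f$, and $\nu=\delta_{\bar f}$ a.e.
\end{theorem}

The supremum in \eqref{1.Lambda} is finite if
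$\bar f+|\na_p^2\bar f|\le C\la p\ra^{-k}$ for some $k>3\sigma+1$; see Appendix
\ref{app.pt}. In the relativistic case, this means $k>4$, which is also the decay
required for a finite energy density.

We give two applications. Let $\mathcal S\subset X$ be the set of data for which
$f^0\in C_c^\infty(\R^6)$ and $U^0$ is smooth with bounded derivatives of all orders.
The next theorem, and no other result of this paper, relies on the preprint
\cite{OAI26}, whose statement is recalled in Section \ref{sec.gen}.

\begin{theorem}[Generic well-posedness in the energy space]\label{thm.gen}
Let $\sigma=1$ and $c=1$. There is a dense $G_\delta$ subset $\mathcal G$ of $X$,
containing $\mathcal S$, such that the following holds for every
$(f^0,U^0)\in\mathcal G$.
\begin{enumerate}[\rm(i)]
\item There exists exactly one global weak solution $(f,U)$. It is smooth if the
datum lies in $\mathcal S$.
\item The solution belongs to $C([0,\infty);X)$, it conserves the energy, and $f(t)$
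is equimeasurable with $f^0$ for all $t>0$.
\item Any global weak solutions whose data converge to $(f^0,U^0)$ in $X$ converge to
$(f,U)$ in the norm $\|\cdot\|_X$, uniformly on bounded time intervals.
\end{enumerate}
\end{theorem}

The second application concerns the limit $c\to\infty$ to the Vlasov--Poisson system
\begin{equation}\label{1.vp}
  \pa_t\bar f+p\cdot\na_x\bar f+\bar E\cdot\na_p\bar f=0,\qquad
  \bar E=\na\Delta^{-1}\int\bar f\,dp .
\end{equation}
This limit is known for classical solutions \cite{Deg86,Sch86}, and with a
quantitative estimate for weak solutions that obey uniform macroscopic bounds
\cite{BrHa22}. We need no such bounds.

\begin{theorem}[Newtonian limit]\label{thm.newt}
Let $\sigma=1$ and $T>0$, and let $(\bar f,\bar E)$ be the classical solution to
\eqref{1.vp} with datum $0\le\bar f^0\in C_c^1(\R^6)$. There exist $R$, $C>0$,
independent of $c\ge1$, such that every weak solution to
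\eqref{1.vl}--\eqref{1.max} on $[0,T]$ satisfies
\begin{align*}
  \sup_{0\le t\le T}&\big(\|f-\bar f\|_2^2+\|E-\bar E\|_2^2+\|B\|_2^2\big)\\
  &\le C\bigg(\|f^0-\bar f^0\|_2^2+\|E^0-\bar E^0\|_2^2+\|B^0\|_2^2
  +\iint_{\{|p|>R\}}\omega f^0dxdp+\frac1{c^2}\bigg).
\end{align*}
\end{theorem}

The new ingredients of this paper are the two relative entropies, \eqref{1.H} and
\eqref{4.H} below, whose growth far from the strong solution is matched exactly to
the kinetic energy. We do not prove uniqueness for every datum in $X$, and we do not
know whether Theorem \ref{thm.ws} holds for algebraic tails.

The paper is organized in the following way. Section \ref{sec.aux} collects identities
for the fields and bounds for the momentum tails of strong solutions. Theorems
\ref{thm.ws} and \ref{thm.ren} are proved in Sections \ref{sec.ws} and \ref{sec.ren},
and the applications in Section \ref{sec.appl}. Appendix \ref{app.test} enlarges the
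class of test functions, and Appendix \ref{app.pt} contains pointwise inequalities.

\subsection*{Notation}

Double integrals are taken over $\R^3_x\times\R^3_p$, $\|\cdot\|_q$ is the $L^q$ norm
in all variables except $t$, and $[u]_0^t=u(t)-u(0)$. Barred quantities such as
$\bar F$ and $\bar j$ are formed from $(\bar f,\bar U)$. We fix a smooth radial
function $0\le\zeta\le1$ that equals one on the unit ball and vanishes outside the
ball of radius two, and we write $\zeta_L=\zeta(\cdot/L)$. Convolution in $x$ with an
even mollifier is denoted by $\eta_\eps*$. Finally, $A(t)=\int_0^ta(s)ds$.


\section{Properties of the fields and of strong solutions}\label{sec.aux}

We allow a source term in Maxwell's equations, since it is needed in Section
\ref{sec.newt}.

\begin{lemma}\label{lem.field}
Let $U$, $\bar U\in C_w([0,T];L^2)$ solve
$$
  \pa_tU=c\M U-(j,0),\qquad\pa_t\bar U=c\M\bar U-(\bar j,0)+S,
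$$
where $j\in L^\infty(0,T;L^1)$, $\bar j$, $S\in L^1(0,T;L^2)$, and
$\bar E\in L^1(0,T;L^\infty)$. Then, for $0\le t\le T$,
\begin{align}
  \bigg[\int U\cdot\bar U\,dx\bigg]_0^t
  &=-\int_0^t\int(j\cdot\bar E+\bar j\cdot E-S\cdot U)\,dxds,\label{2.cross}\\
  \frac12\big[\|\bar U\|_2^2\big]_0^t
  &=-\int_0^t\int(\bar j\cdot\bar E-S\cdot\bar U)\,dxds.\label{2.self}
\end{align}
\end{lemma}

\begin{proof}
The functions $\eta_\eps*U$ and $\eta_\eps*\bar U$ lie in $W^{1,1}(0,T;H^1)$. Since
$\M$ is skew-symmetric, the product rule gives both identities with all factors
mollified. We write the term containing $j$ as
$\int(\eta_\eps*\eta_\eps*j)\cdot\bar E\,dx$. It converges for a.e.\ $s$, because
$\eta_\eps*\eta_\eps*j\to j$ in $L^1$, and it is bounded by $\|j\|_1\|\bar E\|_\infty$.
All other terms pair two $L^2$ functions. The lemma follows by dominated convergence.
\end{proof}

The next lemma shows that \eqref{1.tail} controls the current of the fast particles
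of a strong solution at later times. We set
$$
  R_0=\max\{1,2A(T)\},\qquad
  \theta_R(t)=\bigg\|\int_{\{|p|>R\}}w\bar f(t)\,dp\bigg\|_{L^2_x}.
$$

\begin{lemma}\label{lem.tail}
Let $(\bar f,\bar U)$ be a strong solution satisfying \eqref{1.tail}, and let
$\lambda=2^{-\kappa-1}$. There is a constant $C>0$ such that
\begin{equation}\label{2.theta}
  \theta_R(t)^2\le Cb(t)\exp(-\lambda R^\kappa)\quad\mbox{for }R\ge R_0
  \mbox{ and a.e. }t\in(0,T).
\end{equation}
In particular, $\int w\bar f\,dp\in L^2(0,T;L^2)$.
\end{lemma}

\begin{proof}
Let $r>0$, and let $\chi_0:\R\to[0,1]$ be smooth, nondecreasing, and zero on
$(-\infty,r]$. The radial function $\xi=\chi_0(|p|-A(t))$ satisfies
$\pa_t\xi+\bar E\cdot\na_p\xi\le0$. By Lemma \ref{lem.test} (a), we may test
\eqref{1.vl} with $\xi\zeta_L(p)$. In view of \eqref{1.rad},
$$
  \bigg[\iint\xi\zeta_L\bar f\,dxdp\bigg]_0^t
  \le\frac{C}{L}A(T)\sup_{s\le T}\|\bar f(s)\|_1 .
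$$
We let $L\to\infty$ and $\chi_0\uparrow\mathrm 1_{(r,\infty)}$ and use
\eqref{1.tail}:
\begin{equation}\label{2.mass}
  \iint_{\{|p|>r+A(t)\}}\bar f(t)\,dxdp\le\iint_{\{|p|>r\}}\bar f^0dxdp
  \le C\exp(-r^\kappa).
\end{equation}

For $k\ge0$, let $R_k=2^kR$ and
$n_k(x)=\int_{\{R_k<|p|\le2R_k\}}\bar f(t,x,p)\,dp$. Since $A(t)\le R_k/2$,
inequality \eqref{2.mass} gives $\|n_k\|_1\le C\exp(-(R_k/2)^\kappa)$. For a.e.\ $x$,
we have $\bar f(t,x,\cdot)\in H^1(\R^3)$, and Sobolev's inequality yields
$\|\bar f(t,x,\cdot)\|_{L^6_p}\le Cb(t)$. Hence, $\|n_k\|_\infty\le CR_k^{5/2}b(t)$.
As $w\le CR_k$ on the $k$th shell,
\begin{align*}
  \theta_R(t)&\le C\sum_{k\ge0}R_k\|n_k\|_1^{1/2}\|n_k\|_\infty^{1/2}
  \le Cb(t)^{1/2}\sum_{k\ge0}R_k^{9/4}\exp\big(-\tfrac12(R_k/2)^\kappa\big)\\
  &\le Cb(t)^{1/2}\exp\big(-\tfrac14(R/2)^\kappa\big).
\end{align*}
This is \eqref{2.theta}. The integral of $w\bar f$ over $\{|p|\le R_0\}$ is bounded
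in $L^2_x$ by $C\|\bar f\|_2$, which proves the last statement.
\end{proof}


\section{Weak-strong uniqueness for weak solutions}\label{sec.ws}

\subsection{Existence theory}\label{sec.ex}

The following result is due to DiPerna and Lions \cite{DiLi89}; see \cite{Rei04} for
the relativistic case. It is not used in the proofs, but it shows that our class of
weak solutions is the natural one.

\begin{theorem}[Global weak solutions]
Let (A1)--(A2) hold and let $f^0$ be bounded. Then \eqref{1.vl}--\eqref{1.max} has a
global weak solution.
\end{theorem}

The solution is a weak limit of solutions to regularized systems, and \eqref{1.ineq}
follows by lower semicontinuity. The constant $1$ in $\omega$ merely adds
$\|f(t)\|_1\le\|f^0\|_1$ to the usual energy inequality. The classical solutions of
\cite{GlSt86} have a bounded field and a density of class $C^1$ with compact support
on compact time intervals. If their energy is finite, they satisfy \eqref{1.strong}
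and \eqref{1.tail}.

\subsection{Relative entropy inequality}

We compare a weak solution with a pair $(\bar f,\bar U)$ that solves the system up to
residuals:
\begin{equation}\label{3.res}
  \pa_t\bar f+v\cdot\na_x\bar f+\bar F\cdot\na_p\bar f=r,\qquad
  \pa_t\bar U=c\M\bar U-(\bar j,0)+S .
\end{equation}
Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and
$\chi=1$ on $[2,\infty)$. For $R\ge R_0$, we define
\begin{equation}\label{3.psi}
  \psi(t,p)=\omega(p)\,\chi\bigg(\frac{|p|-A(t)}{R}\bigg),\qquad\phi=\omega-\psi .
\end{equation}
Both functions are radial in $p$. Furthermore, $\psi=0$ for $|p|\le R$ and $\phi=0$
for $|p|\ge3R$.

\begin{lemma}\label{lem.rel}
Let $(f,U)$ be a weak solution. Let $\bar f\ge0$ and $\bar U$ belong to
$C_w([0,T];L^2)$ and satisfy \eqref{1.strong} and \eqref{3.res}, where $r$, $S$, and
$\int w\bar f\,dp$ lie in $L^1(0,T;L^2)$. Then the functional \eqref{1.H} satisfies
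\begin{equation}\label{3.rel}
  H_R(t)\le H_R(0)+\int_0^t(I_1+I_2+I_3+I_4+I_5)\,ds\quad\mbox{for }0\le t\le T,
\end{equation}
where
\begin{align*}
  I_1&=\iint f(\pa_t\psi+\bar E\cdot\na_p\psi)\,dxdp,\\
  I_2&=-\mu\iint(f-\bar f)(F-\bar F)\cdot\na_p\bar f\,dxdp,\\
  I_3&=-\iint(f-\bar f)(E-\bar E)\cdot\na_p\phi\,dxdp,\\
  I_4&=\iint\bar f(E-\bar E)\cdot\na_p\psi\,dxdp,\\
  I_5&=-\mu\iint(f-\bar f)r\,dxdp-\int(U-\bar U)\cdot S\,dx .
\end{align*}
\end{lemma}

\begin{proof}
{\em Step 1: The densities.} By \eqref{1.elem}, we have
$\|\bar F\cdot\na_p\bar f\|_2\le2b\|\bar U\|_2$. Thus,
$$
  \pa_t\bar f+v\cdot\na_x\bar f=q:=r-\bar F\cdot\na_p\bar f\in L^1(0,T;L^2).
$$
The function $\varphi=\zeta_L(p)\,\eta_\eps*\bar f$ solves
$\pa_t\varphi+v\cdot\na_x\varphi=\zeta_L\,\eta_\eps*q$ and is admissible by Lemma
\ref{lem.test} (b). Using \eqref{1.rad}, we obtain
$$
  \bigg[\iint f\varphi\,dxdp\bigg]_0^t=\int_0^t\iint f\big(\zeta_L\,\eta_\eps*q
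  +\zeta_LF\cdot\eta_\eps*\na_p\bar f+(\eta_\eps*\bar f)E\cdot\na\zeta_L\big)dxdpds .
$$
Since $\|\eta_\eps*\bar f\|_{L^\infty_xL^2_p}\le C_\eps\|\bar f\|_2$, the last term is
at most $C_\eps/L$. In the second term, $fF/w$ is bounded in $L^1_xL^2_p$, and
$w\na_p\bar f$ has norm $b$ in $L^\infty_xL^2_p$. We let first $L\to\infty$ and then
$\eps\to0$, after moving the mollifier onto $fF/w$. This leads to
\begin{equation}\label{3.cross}
  \bigg[\iint f\bar f\,dxdp\bigg]_0^t
  =\int_0^t\iint f\big(r+(F-\bar F)\cdot\na_p\bar f\big)dxdpds .
\end{equation}
Multiplying the equation for $\varphi$ by $\varphi$ and passing to the same limits,
we find that $\frac12[\|\bar f\|_2^2]_0^t=\int_0^t\iint\bar fq\,dxdpds$. Next, for
a.e.\ $(s,x)$, \eqref{1.rad} shows that
$$
  \int\bar fF\cdot\na_p\bar f\,dp
  =-\frac12\lim_{L\to\infty}\int\bar f^2E\cdot\na\zeta_L\,dp=0,
$$
and the same holds with $\bar F$ in place of $F$. We combine these identities with
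\eqref{3.cross} and $\|f(t)\|_2\le\|f^0\|_2$:
\begin{equation}\label{3.L2}
  \frac12\big[\|f-\bar f\|_2^2\big]_0^t
  \le-\int_0^t\iint(f-\bar f)\big(r+(F-\bar F)\cdot\na_p\bar f\big)dxdpds .
\end{equation}

{\em Step 2: The fields and the fast particles.} We expand
$$
  J:=\frac12\|U-\bar U\|_2^2+\iint\psi f\,dxdp
  =\E(f,U)-\iint\phi f\,dxdp-\int U\cdot\bar U\,dx+\frac12\|\bar U\|_2^2 .
$$
The first term on the right does not exceed its initial value. For the second one, we
test \eqref{1.vl} with $\phi$, which Lemma \ref{lem.test} (a) allows. For the last
two, we apply Lemma \ref{lem.field}; note that $\|j\|_1\le\|\omega f\|_1$. Therefore,
\begin{align*}
  [J]_0^t\le{}&-\int_0^t\iint f(\pa_t\phi+E\cdot\na_p\phi)\,dxdpds\\
  &+\int_0^t\int\big(j\cdot\bar E+\bar j\cdot(E-\bar E)-(U-\bar U)\cdot S\big)dxds .
\end{align*}
The field $E$ meets $f$ only on the bounded set $\{|p|\le3R\}$, so every integral is
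finite. We insert $\pa_t\phi=-\pa_t\psi$ and write $v=\na_p\phi+\na_p\psi$ in $j$ and
$\bar j$. This gives
$$
  [J]_0^t\le\int_0^t\bigg(I_1+I_3+I_4-\int(U-\bar U)\cdot S\,dx\bigg)ds .
$$
Adding $\mu$ times \eqref{3.L2} proves \eqref{3.rel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ws}}\label{sec.proof}

By Lemma \ref{lem.tail}, we can apply Lemma \ref{lem.rel} with $r=0$ and $S=0$, so
that $I_5=0$. All constants below are independent of $R\ge R_0$ and of $(f,U)$.

Since $\chi'\ge0$, $|\bar E|\le a$, and $|v|\le\omega$, the moving cutoff satisfies
$$
  \pa_t\psi+\bar E\cdot\na_p\psi=\chi\,\bar E\cdot v
  +\frac{\omega}{R}\chi'\bigg(\bar E\cdot\frac{p}{|p|}-a\bigg)\le a\psi .
$$
As $f\ge0$, it follows that
\begin{equation}\label{3.I1}
  I_1\le aH_R .
\end{equation}
For the next two terms, we use the inequality
$$
  \mu\|f-\bar f\|_2\|U-\bar U\|_2\le\sqrt\mu\,H_R=R^{\kappa_0}H_R .
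$$
Together with $|F-\bar F|\le2w|U-\bar U|$, it yields
\begin{equation}\label{3.I2}
  I_2\le2\mu b\|f-\bar f\|_2\|U-\bar U\|_2\le2bR^{\kappa_0}H_R .
\end{equation}
The factor $\chi'$ is supported in $\{R\le|p|\le3R\}$, where $\omega/R\le Cw$. Hence,
$|\na_p\phi|+|\na_p\psi|\le Cw$ and
$\|\na_p\phi\|_{L^2_p}\le CR^{\sigma+1/2}=C\mu$. We infer that
\begin{align*}
  I_3&\le C\mu\|f-\bar f\|_2\|E-\bar E\|_2\le CR^{\kappa_0}H_R,\\
  I_4&\le C\theta_R\|E-\bar E\|_2\le H_R+Cb\exp(-\lambda R^\kappa),
\end{align*}
where the last step uses \eqref{2.theta}. The function $H_R$ is bounded on $[0,T]$ by
\eqref{1.ineq}, and $a$, $b\in L^1(0,T)$. Gronwall's lemma therefore gives
$$
  H_R(t)\le C\exp(CR^{\kappa_0})\big(H_R(0)+\exp(-\lambda R^\kappa)\big).
$$
At the initial time, $f^0\le\bar f^0+(f^0-\bar f^0)_+$ and \eqref{1.tail} show that
$$
  H_R(0)\le\mu\delta+\iint_{\{|p|>R\}}\omega\bar f^0dxdp
  \le\mu\delta+C\exp(-\lambda R^\kappa).
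$$
Since $1\le\mu\le\exp(2R^{\kappa_0})$, we arrive at
\begin{equation}\label{3.final}
  \|f(t)-\bar f(t)\|_2^2+\|U(t)-\bar U(t)\|_2^2
  \le C\exp(CR^{\kappa_0})\big(\delta+\exp(-\lambda R^\kappa)\big)
\end{equation}
for all $R\ge R_0$ and $0\le t\le T$.

If $\delta=0$, the right-hand side tends to zero as $R\to\infty$, because
$\kappa>\kappa_0$. If $0<\delta\le1$, we choose
$R=R_0+(\lambda^{-1}\log(1/\delta))^{1/\kappa}$. The right-hand side of
\eqref{3.final} is then at most
$C\delta\exp(C(\log(1/\delta))^{\kappa_0/\kappa})$. As $\kappa_0/\kappa<1$, this
implies \eqref{1.stab} for every $\alpha<1$. \qed


\section{Weak-strong uniqueness for renormalized solutions}\label{sec.ren}

\subsection{Weak and renormalized solutions}

The approximation in \cite{Rei04} smooths the current in Maxwell's equations and
leaves the Vlasov equation unchanged. We check that weak solutions obtained in such a
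way are renormalized.

\begin{lemma}\label{lem.ren}
Let the fields $U_k$ be continuous and Lipschitz continuous in $x$, and let
$f_k\ge0$ be the solution to \eqref{1.vl} with field $U_k$, given by the method of
characteristics. Suppose that $(f_k,U_k)$ converges weakly* in $L^\infty(0,T;L^2)$ to
a weak solution $(f,U)$ and that $f_k(0)\to f^0$ in $L^1$. Then $(f,U)$ is a
renormalized solution.
\end{lemma}

\begin{proof}
A subsequence of $(f_k)$ generates a Young measure $\nu$. Its barycenter is $f$,
since $(f_k)$ is bounded in $L^2$. For $\beta\in C_b^1$, the bounded function
$\beta(f_k)$ is constant along the characteristics. Thus,
$$
  (\pa_t+v\cdot\na_x)\beta(f_k)=-\diver_p\big(F_k\beta(f_k)\big),
$$
and both $\beta(f_k)$ and $F_k\beta(f_k)$ are bounded in $L^2_{\rm loc}$. Under these
conditions, the velocity averaging lemma \cite{DiLi89,Rei04} states that
$\int\beta(f_k)\xi\,dp$ is relatively compact in $L^2_{\rm loc}((0,T)\times\R^3)$ for
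every $\xi\in C_c^\infty(\R^3)$. These averages are uniformly bounded, so they
converge to $\int\la\nu,\beta\ra\xi\,dp$ in $L^2((0,T)\times K)$ for compact sets $K$.
We can therefore pass to the limit in their products with $U_k$. This proves
\eqref{1.ren} for test functions $\varphi_1(t,x)\varphi_2(p)$, and the general case
follows by density.
\end{proof}

\subsection{Relative entropy inequality}

For $z$, $y\ge0$, we use the triangular discrimination, a distance familiar from
statistics:
$$
  h(z|y)=\frac{(z-y)^2}{z+y}=z+y-g(z,y),\qquad g(z,y)=\frac{4zy}{z+y},
$$
with $h=g=0$ at the origin. It is quadratic near $z=y$, and it differs from $z$ by at
most $3y$. The relative entropy is
\begin{equation}\label{4.H}
  H=\iint\omega\la h\ra\,dxdp+\frac12\|U-\bar U\|_2^2 .
\end{equation}
Here and below, $h$, $g$, and $\pa_yg$ are evaluated at $(z,\bar f)$, and
$\la\cdot\ra$ is the average in $z$ with respect to $\nu$. At $t=0$, we take
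$\nu=\delta_{f^0}$. On the set $\{\bar f=0\}$, we have $\na_p\bar f=0$, and all terms
that contain $\na_p\bar f$ or $\na_p\sqrt{\bar f}$ are understood to vanish.

\begin{lemma}\label{lem.rel2}
Under the assumptions of Theorem \ref{thm.ren}, for a.e.\ $t\in(0,T)$,
\begin{align}
  H(t)\le H(0)+\int_0^t\iint\Big(&\bar E\cdot v\,\la h\ra
  +(E-\bar E)\cdot v\,\la2\bar f-g\ra\label{4.rel}\\
  &-\omega\la\pa_yg-1\ra(F-\bar F)\cdot\na_p\bar f\Big)dxdpds .\nonumber
\end{align}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, \eqref{1.elem}, and the energy inequality for
$\bar f$,
\begin{equation}\label{4.int}
  \bigg\|\int\big(|v|\bar f+w\omega|\na_p\bar f|\big)dp\bigg\|_{L^2_x}
  \le C\Lambda\|\omega\bar f\|_1^{1/2}\in L^1(0,T).
\end{equation}
In particular, $\bar j\in L^1(0,T;L^2)$, so Lemma \ref{lem.field} applies with $S=0$.
We expand
\begin{equation}\label{4.exp}
  H=\E(f,U)+\E(\bar f,\bar U)-\int U\cdot\bar U\,dx-\iint\omega\la g\ra\,dxdp .
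\end{equation}
Only the last term needs a new argument.

Let $\beta_k(z)=\exp(-k/z)$ for $k>0$, with $\beta_k(0)=0$. Then $\beta_k\in C_b^1$,
$\beta_k'\ge0$, and
$$
  g(z,y)=4\int_0^\infty\beta_k(z)\beta_k(y)\,dk,\qquad
  \pa_yg(z,y)=4\int_0^\infty\beta_k(z)\beta_k'(y)\,dk\quad(y>0).
$$
Moreover, $0\le g\le4y$ and $0\le\pa_yg\le4$. Since $\bar f$ solves \eqref{1.vl}
pointwise,
$$
  (\pa_t+v\cdot\na_x+F\cdot\na_p)\beta_k(\bar f)
  =\beta_k'(\bar f)(F-\bar F)\cdot\na_p\bar f .
$$
In \eqref{1.ren}, we choose $\beta=\beta_k$ and
$\varphi=4\tau(t)Z\omega\beta_k(\bar f)$, where $\tau\in C_c^1([0,T))$ and
$Z=\zeta_{L'}(x)\zeta_L(p)$. We integrate over $k\in(0,\infty)$; the bounds for $g$
and $\pa_yg$ justify the use of Fubini's theorem. As $\tau$ is arbitrary, we obtain
for a.e.\ $t$
\begin{align*}
  \bigg[\iint Z\omega\la g\ra\,dxdp\bigg]_0^t
  ={}&\int_0^t\iint Z\big(E\cdot v\,\la g\ra
  +\omega\la\pa_yg\ra(F-\bar F)\cdot\na_p\bar f\big)dxdpds\\
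  &+\int_0^t\iint\omega\la g\ra(v\cdot\na_xZ+E\cdot\na_pZ)\,dxdpds .
\end{align*}
For fixed $L$, the term with $\na_xZ$ is $O(1/L')$. For $L\ge1$, the integrand with
$\na_pZ$ is bounded by $C|E||v|\bar f\,\mathrm 1_{\{|p|\ge L\}}$. By \eqref{4.int} and
dominated convergence, we may let $L'\to\infty$ and then $L\to\infty$ through the
integers:
\begin{equation}\label{4.cross}
  \bigg[\iint\omega\la g\ra\,dxdp\bigg]_0^t
  =\int_0^t\iint\big(E\cdot v\,\la g\ra
  +\omega\la\pa_yg\ra(F-\bar F)\cdot\na_p\bar f\big)dxdpds .
\end{equation}
An integration by parts in $p$, with the same cutoff, shows that
\begin{equation}\label{4.zero}
  0=\int_0^t\iint\big(\omega(F-\bar F)\cdot\na_p\bar f
  +(E-\bar E)\cdot v\bar f\big)dxdpds .
\end{equation}

We insert the two energy inequalities, \eqref{2.cross}, and \eqref{4.cross} into
\eqref{4.exp}, and we add \eqref{4.zero}. The terms containing $\na_p\bar f$ give the
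last term in \eqref{4.rel}. The other terms are the average of
$$
  \bar E\cdot v\,z+E\cdot v\,(\bar f-g)+(E-\bar E)\cdot v\bar f
  =\bar E\cdot v\,h+(E-\bar E)\cdot v\,(2\bar f-g).
$$
This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ren}}

Because $|v|\le\omega$, the first term in \eqref{4.rel} contributes at most
$\Lambda H$ at each time. For the other two terms, we use Lemma \ref{lem.pt}, the
inequality $\la\sqrt h\ra\le\la h\ra^{1/2}$, and \eqref{1.elem}. Their sum is bounded
pointwise by
$$
  |U-\bar U|\,(\omega\la h\ra)^{1/2}
  \Big(2\sqrt2\sqrt{\bar f}+12w\sqrt\omega\,|\na_p\sqrt{\bar f}|\Big).
$$
We apply the Cauchy--Schwarz inequality first in $p$ and then in $x$. The integral of
this expression is at most
$$
  C\Lambda\|U-\bar U\|_2\bigg(\iint\omega\la h\ra\,dxdp\bigg)^{1/2}\le C\Lambda H,
$$
with an absolute constant $C$. By \eqref{4.exp} and the energy inequalities, $H$ is
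essentially bounded. Gronwall's lemma yields
$H(t)\le H(0)\exp(C\int_0^t\Lambda\,ds)$ for a.e.\ $t$.

Since $h$ is convex in $z$, Jensen's inequality and \eqref{B.1} give $D(t)\le H(t)$
and $H(0)\le2D(0)$. This proves the estimate. If the data are equal, then $H=0$
a.e. Hence, $\la h\ra=0$, which forces $\nu=\delta_{\bar f}$. \qed


\section{Applications}\label{sec.appl}

\subsection{Generic well-posedness}\label{sec.gen}

Throughout this subsection, $\sigma=1$ and $c=1$. We use the following result.

\begin{theorem}[\cite{OAI26}]\label{thm.oai}
For every datum in $\mathcal S$, the relativistic system
\eqref{1.vl}--\eqref{1.max} has a smooth solution that exists for all $t\ge0$.
\end{theorem}

The passage from stability at a dense set of data to generic uniqueness is the Baire
category argument of Orlicz \cite{Orl32}. Lions used it for the two-dimensional Euler
equations \cite[Chapter 4]{Lio96}.

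\begin{proof}[Proof of Theorem \ref{thm.gen}]
{\em Step 1: Smooth solutions are strong.} Let $(\bar f,\bar U)$ be a solution from
Theorem \ref{thm.oai}, and let $T>0$. Since $|v|<1$, the characteristics that start
in a compact set stay in a bounded region of $x$ up to time $T$. The field is bounded
there, so their momenta stay bounded as well. Thus, the characteristic flow exists on
$[0,T]$, and it preserves volume. It follows that $\bar f$ has compact support in
$[0,T]\times\R^6$ and that $\bar f(t)$ is equimeasurable with $\bar f^0$.

Let $U_1$ solve $\pa_tU_1=\M U_1$ with datum $\bar U^0$. Then
$U_1\in C([0,T];L^2)$. The local energy estimate for the derivatives up to order two
and Sobolev's inequality show that $U_1$ is bounded. The difference $\bar U-U_1$ is
smooth, and it has compact support by the finite speed of propagation. Hence,
$\bar U\in C([0,T];L^2)$ is bounded. The energy is conserved by \eqref{2.self} and
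$\frac{d}{dt}\iint\omega\bar f\,dxdp=\int\bar j\cdot\bar E\,dx$. So
$(\bar f,\bar U)\in C([0,T];X)$ is a strong solution that satisfies \eqref{1.tail}.

{\em Step 2: Stability in $X$.} For any weak solution $(f,U)$, we write
$|f-\bar f|=(f-\bar f)+2(\bar f-f)_+$. We use the energy inequality for $f$, the
energy identity for $\bar f$, and the compact support of $\bar f$:
$$
  \|\omega(f-\bar f)(t)\|_1\le\E(f^0,U^0)-\E(\bar f^0,\bar U^0)
  +\|\bar U\|_2\|U-\bar U\|_2+C\|f-\bar f\|_2 .
$$
Together with Theorem \ref{thm.ws}, this has the following consequence. For every
$z\in\mathcal S$ and $k\in\mathbb N$, there is an open ball $\mathcal B(z,k)$ in $X$,
centered at $z$, such that all global weak solutions with data in $\mathcal B(z,k)$
stay within distance $1/k$ of the smooth solution with datum $z$ on $[0,k]$. The
distance is measured by $\|\cdot\|_X$.

{\em Step 3: $\mathcal S$ is dense in $X$.} Let $(f,U)\in X$ and choose
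$0\le f_n\in C_c^\infty$ with $\|f_n-f\|_2+\|\omega(f_n-f)\|_1\to0$. Splitting the
momentum integral at an optimal radius, we find for any $u\ge0$ that
$\int u\,dp\le C\|u\|_{L^2_p}^{2/5}\|\omega u\|_{L^1_p}^{3/5}$. By H\"older's
inequality,
$$
  \bigg\|\int u\,dp\bigg\|_{5/4}\le C\|u\|_2^{2/5}\|\omega u\|_1^{3/5}.
$$
Thus, $\rho_n=\int f_n\,dp$ converges to $\rho=\int f\,dp$ in
$L^1\cap L^{5/4}\subset L^{6/5}$. The Hardy--Littlewood--Sobolev inequality gives
$\na\Delta^{-1}\rho_n\to\na\Delta^{-1}\rho$ in $L^2$. The data $f_n$ and
$$
  E_n=\na\Delta^{-1}\rho_n+\eta_{1/n}*(E-\na\Delta^{-1}\rho),\qquad B_n=\eta_{1/n}*B
$$
belong to $\mathcal S$ and converge to $(f,U)$ in $X$.

{\em Step 4: End of the proof.} By Baire's theorem,
$$
  \mathcal G=\bigcap_{k\ge1}\bigcup_{z\in\mathcal S}\mathcal B(z,k)\supset\mathcal S
$$
is a dense $G_\delta$ set. Let $z^0\in\mathcal G$ and $z_n\to z^0$ in $X$. For each
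$k$, one of the balls $\mathcal B(z,k)$ contains $z^0$ and all but finitely many
$z_n$. Any two global weak solutions with data in this ball differ by at most $2/k$
on $[0,k]$. This proves uniqueness.

If we choose $z_n\in\mathcal S$, the corresponding smooth solutions form a Cauchy
sequence in $C([0,T];X)$ for every $T$. Strong convergence allows us to pass to the
limit in \eqref{1.vl}--\eqref{1.max}, in the conservation of energy, and in the
equimeasurability. The limit is therefore a global weak solution with the properties
in (ii). Statement (iii) follows from the same bound $2/k$ for general $z_n$.
\end{proof}

\subsection{The Newtonian limit}\label{sec.newt}

For $0\le\bar f^0\in C_c^1(\R^6)$, system \eqref{1.vp} has a global solution
$\bar f\in C^1$ whose support is compact on every bounded time interval \cite{Pfa92}.
In particular, $\bar E$ is bounded in $L^2\cap L^\infty$ on such intervals.

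\begin{proof}[Proof of Theorem \ref{thm.newt}]
The current $j_0=\int p\bar f\,dp$ is of class $C^1$ and has compact support in
$[0,T]\times\R^3$. Hence, $B_1=-\curl\Delta^{-1}j_0$ and $\pa_tB_1$ are bounded in
$L^2\cap L^\infty$. The continuity equation gives
$\pa_t\bar E=-\na\Delta^{-1}\diver j_0=\curl B_1-j_0$. Since $\curl\bar E=0$, the pair
consisting of $\bar f$ and $\bar U=(\bar E,B_1/c)$ satisfies \eqref{3.res} with
$$
  r=(v-p)\cdot\na_x\bar f+\frac{1}{c^2}(v\times B_1)\cdot\na_p\bar f,\qquad
  S=\bigg(\int(v-p)\bar f\,dp,\ \frac1c\pa_tB_1\bigg).
$$
We have $|v-p|\le|p|^3/(2c^2)$ and $|v|\le|p|$. Therefore, $\|r\|_2+\|S\|_2\le C/c$ on
$[0,T]$.

We fix $R\ge R_0$ such that $\bar f=0$ for $|p|\ge R$ on $[0,T]$, and we apply Lemma
\ref{lem.rel}. The number $R$ and the functions $a$ and $b$ do not depend on $c$.
Estimates \eqref{3.I1} and \eqref{3.I2} remain valid, since they use only
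\eqref{1.elem}. Again by \eqref{1.elem}, $\|\na_p\phi\|_{L^2_p}$ is bounded uniformly
in $c$, so $I_3\le CH_R$. The term $I_4$ vanishes by the choice of $R$, and
$I_5\le H_R+C/c^2$. Gronwall's lemma gives $H_R(t)\le C(H_R(0)+c^{-2})$. The theorem
follows, because $\|\bar B\|_2\le C/c$ and
$0\le\psi\le\omega\mathrm 1_{\{|p|>R\}}$.
\end{proof}


\begin{appendix}

\section{Admissible test functions}\label{app.test}

\begin{lemma}\label{lem.test}
Let $(f,U)$ be a weak solution. The identity
\begin{equation}\label{A.1}
  \bigg[\iint f\varphi\,dxdp\bigg]_0^t=\int_0^t\iint
  f(\pa_t\varphi+v\cdot\na_x\varphi+F\cdot\na_p\varphi)\,dxdpds
\end{equation}
holds for all $t\in[0,T]$ if $\varphi$ vanishes for large $|p|$ and satisfies one of
the following conditions:
\begin{enumerate}[\rm(a)]
\item $\varphi$ is independent of $x$ and lies in $W^{1,1}(0,T;C^1_b(\R^3_p))$;
\item $\varphi\in W^{1,1}(0,T;L^2)$, $\na_x\varphi\in L^1(0,T;L^2)$, and
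$\na_p\varphi\in L^1(0,T;L^\infty_xL^2_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded momenta, $f$ is bounded in $L^1\cap L^2$ and $fF$ is bounded in
$L^1_xL^2_p$, uniformly in time. By weak continuity, \eqref{A.1} holds for smooth
functions with compact support in $(x,p)$. By approximation, it holds for all
$\varphi\in W^{1,1}(0,T;C^1_b)$ with a fixed compact support.

In case (a), we use $\zeta_L(x)\varphi$. The additional term is $O(1/L)$, and the
other terms converge by dominated convergence. In case (b), we use the mollification
of $\zeta_L(x)\varphi$ in $(x,p)$. As the mollifier is removed, the terms without $F$
converge by convergence in $L^2$. In the term with $F$, we move the mollifier onto
$fF$, which converges in $L^1_xL^2_p$ for a.e.\ $s$; an integrable majorant in time is
$C\|\na_p\varphi(s)\|_{L^\infty_xL^2_p}$. Finally, we let $L\to\infty$ as before.
\end{proof}

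\section{Pointwise estimates}\label{app.pt}

\begin{lemma}\label{lem.pt}
The function $h(z|y)$ is convex in $z$, and for $z$, $y\ge0$,
\begin{equation}\label{B.1}
  (\sqrt z-\sqrt y)^2\le h(z|y)\le2(\sqrt z-\sqrt y)^2 .
\end{equation}
Moreover, for $y>0$,
$$
  |2y-g(z,y)|\le2\sqrt{y\,h(z|y)},\qquad|\pa_yg(z,y)-1|\le3\sqrt{h(z|y)/y}.
$$
\end{lemma}

\begin{proof}
Convexity follows from $h=z-3y+4y^2/(z+y)$, and \eqref{B.1} follows from
$z+y\le(\sqrt z+\sqrt y)^2\le2(z+y)$. A computation gives
$$
  2y-g=2y\,\frac{y-z}{z+y},\qquad\pa_yg-1=\frac{3z+y}{z+y}\,\frac{z-y}{z+y}.
$$
It remains to note that $|z-y|/(z+y)\le\sqrt{h/y}$.
\end{proof}

Finally, we verify the sufficient condition stated after Theorem \ref{thm.ren}, using
a local form of Glaeser's inequality. Let $0\le u\in C^2(\R^3)$, let $u(p)>0$, and let
$K$ bound the Hessian of $u$ on the unit ball around $p$. Taylor's formula shows that
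$$
  0\le u(p)-s|\na u(p)|+\frac{K}{2}s^2\quad\mbox{for }0\le s\le1 .
$$
The choice $s^2=u(p)/(u(p)+K)$ leads to $|\na\sqrt u(p)|^2\le u(p)+K$. Thus, the bound
$\bar f+|\na_p^2\bar f|\le C\la p\ra^{-k}$ implies that
$w^2\omega|\na_p\sqrt{\bar f}|^2\le C\la p\ra^{3\sigma-2-k}$, which is integrable for
$k>3\sigma+1$.

\end{appendix}


\end{document}
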